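\documentclass{amsart}
\usepackage{amssymb,amscd,amsmath,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\maF}{\mathcal F}
\newcommand{\maG}{\mathcal G}
\newcommand{\maH}{\mathcal H}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\begin{document}

\title[Baum--Connes and Hausdorff holonomy]{A counterexample to the
Baum--Connes conjecture for foliations with Hausdorff holonomy groupoid}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a $C^{\infty,0}$ foliation by surfaces of a closed
six-dimensional manifold whose holonomy groupoid is Hausdorff and whose
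Baum--Connes assembly map is not surjective. The foliation is $C^\infty$
outside a closed submanifold of codimension two, and its holonomy groups
are torsion free. The counterexamples for foliations found by Higson,
Lafforgue, and Skandalis have non-Hausdorff holonomy groupoids.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $\maF$ be a foliation of a closed manifold $V$, and let $\maG$ be its
holonomy groupoid. An operator that is elliptic along the leaves has an
analytic index in the $K$-theory of the reduced $C^*$-algebra
$C^*_r(\maG)$. More generally, index theory provides an {\em assembly map}
\begin{equation}\label{eq.mu}
  \mu : K^{\rm top}_*(\maG) \to K_*(C^*_r(\maG)),
\end{equation}
whose domain is defined topologically. The Baum--Connes conjecture for
foliations \cite{BC, ConnesSurvey} predicts that $\mu$ is an isomorphism.
Tu proved it when $\maG$ is Hausdorff and amenable \cite{Tu}. See
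\cite{GJV} for a survey.

Higson, Lafforgue, and Skandalis \cite{HLS} showed that the conjecture is
false in general. They gave counterexamples among Hausdorff groupoids and
counterexamples among holonomy groupoids of foliations. However, their
holonomy groupoids are not Hausdorff, and their Hausdorff groupoids are not
holonomy groupoids of foliated manifolds. The variants of their \'etale
example studied in \cite{AFS, Willett} have totally disconnected spaces of
units. To our knowledge, the conjecture has remained open for foliated
manifolds with Hausdorff holonomy groupoid.

The basic example of \cite{HLS} uses finite quotients of a group that
converge to the group itself. The following elementary fact shows why this
is hard to reconcile with the Hausdorff property on a manifold.

\begin{proposition}\label{prop.easy}
Let a discrete group act on a connected manifold. The groupoid of germs of
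the action is Hausdorff if, and only if, every element that acts trivially
on some non-empty open set acts trivially everywhere.
\end{proposition}

Indeed, the set of points where a given element has trivial germ is open,
and the Hausdorff property says that it is also closed. So a relation that
holds near one orbit spreads over the whole manifold. We shall get around
this by arranging that a relation stops being {\em defined} before it stops
being true. Our main result is the following.

\begin{theorem}\label{thm.main}
Let $\Sigma$ be the closed orientable surface of genus two. The manifold
$V = \Sigma \times S^2 \times S^1 \times S^1$ carries a two-dimensional
foliation $\maF$ of class $C^{\infty,0}$ with the following properties:
\begin{enumerate}[(i)]
\item $\maF$ is $C^\infty$ outside a closed submanifold of codimension two;
\item the holonomy groupoid $\maG$ is Hausdorff, and all holonomy groups
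are free, hence torsion free;
\item the map $K_1(C^*(\maG)) \to K_1(C^*_r(\maG))$ is not surjective.
\end{enumerate}
In particular, the assembly map \eqref{eq.mu} is not surjective.
\end{theorem}

Here $C^*(\maG)$ is the full $C^*$-algebra. The class $C^{\infty,0}$ (smooth
along the leaves, continuous transversally) is the customary one in
longitudinal index theory \cite{ConnesInt, MS}. Our foliation has a
continuous tangent plane field, but we do not obtain transverse
differentiability along the exceptional submanifold. Thus the conjecture is
disproved for $C^{\infty,0}$ foliations with Hausdorff holonomy groupoid,
while the same question for transversally $C^1$ foliations is not settled
here.

The method is suggested by the work of Monthubert and Nistor \cite{MN} on
manifolds with corners. To build their classifying space, they thicken the
manifold by Euclidean coordinates, which does not change the Morita class of
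its groupoid. They then delete closed sets defined by the new coordinates,
so that pieces which must be kept apart become disconnected. This is
effective because their groupoid only contains arrows that can be joined to
a unit. They also compare $K$-theory groups one face at a time, the faces
corresponding to cylindrical ends. We use the same three operations.
\begin{enumerate}[(1)]
\item We thicken each graph of an expander family by planar discs. This
gives an action of the free group $\Gamma$ on $S^2$, with finite orbits
accumulating at a fixed point.
\item We add a coordinate $s$ that records a slowly varying ``height,'' and
we delete the region $|s| \ge 1$. The height is chosen so that every cycle
of the graph is cut before it can acquire holonomy. The paths that survive
form a Hausdorff \'etale groupoid $G$.
\item We replace each cut edge by cylindrical ends that spiral onto tori.
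This gives a foliation of a closed manifold. The added leaves have no effect
on the question of surjectivity.
\end{enumerate}

Several other ideas are borrowed. The use of a Kazhdan-type projection
together with the $K$-amenability of $\Gamma$ comes from \cite{HLS}. The
asymptotic commutation of slowly varying functions with local operators is
standard in coarse geometry \cite{Roe}. The spiralling in step (3) is
Wilson's plug \cite{Wilson}. The new ingredient is the height function of
step (2). Because of the cutting, the projection of \cite{HLS} is no longer
available, and the class that is not an index is a loop built from it in the
variable $s$. This is why it lies in $K_1$.

The paper is arranged as follows. Section \ref{sec.basic} fixes the
terminology, lists the results that we quote, and introduces the planar
models of a finite graph. In Section \ref{sec.G} we define $G$ and prove
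that it is Hausdorff. Section \ref{sec.prop} produces a class in
$K_1(C^*_r(G))$ that does not come from the full algebra. The closed foliated
manifold is built in Section \ref{sec.ends}, and Theorem \ref{thm.main} is
deduced in Section \ref{sec.thm}. The last section shows that planar models
exist.

\section{Basic definitions}\label{sec.basic}

General references for this section are \cite{ConnesSurvey, MS} for
foliations and \cite{Williams} for groupoid $C^*$-algebras.

\subsection{Foliations and holonomy}
A foliation of dimension $p$ of a smooth manifold $V$ is {\em of class
$C^{\infty,0}$} if it has an atlas of topological foliation charts
$\kappa : \RR^p \times \RR^q \to V$ such that each $\kappa(\,\cdot\,,z)$ is
a smooth immersion and all derivatives of $\kappa$ in the first $p$
variables are jointly continuous.

The arrows of the holonomy groupoid $\maG$ are the leafwise paths, two paths
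with the same endpoints being identified when they induce the same germ on
transversals. We shall use the usual criterion \cite{Wink}: $\maG$ is
Hausdorff if, and only if, no leafwise loop has a non-trivial holonomy germ
that is a limit of trivial germs.

\subsection{Groupoid $C^*$-algebras}
Let $\maH$ be a second countable, locally compact, Hausdorff groupoid with a
Haar system. We denote by $\Lambda : C^*(\maH) \to C^*_r(\maH)$ the
canonical map and by $\maH_Y$ the restriction of $\maH$ to a set of units
$Y$. The following results are known.
\begin{enumerate}[(A)]
\item The assembly map factors through
$\Lambda_* : K_*(C^*(\maH)) \to K_*(C^*_r(\maH))$ \cite{HLS, Tu}.
\item If $U$ is an open invariant set with complement $Y$, then
$$0 \to C^*(\maH_U) \to C^*(\maH) \to C^*(\maH_Y) \to 0$$
is exact. The algebra $C^*_r(\maH_U)$ is an ideal of $C^*_r(\maH)$, and
restriction defines a surjection $C^*_r(\maH) \to C^*_r(\maH_Y)$ that
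vanishes on it \cite{HLS, Williams}.
\item Equivalent groupoids have Morita equivalent full algebras and Morita
equivalent reduced algebras, compatibly with $\Lambda$ \cite{MRW, SW1}. This
applies to a holonomy groupoid and its restriction to a transversal meeting
every leaf.
\item If the orbit space of $\maH$ is $T_0$ and the isotropy groups are
amenable, then $\Lambda$ is an isomorphism \cite{SW2}.
\end{enumerate}
If $\maH$ is \'etale and $x$ is a unit, $\pi_x$ denotes the regular
representation on $\ell^2(\maH_x)$, where $\maH_x$ is the set of arrows with
source $x$. The reduced norm is $\sup_x \|\pi_x(\,\cdot\,)\|$. Units in the
same orbit give equivalent representations.

\subsection{The free group and its quotients}
Let $\Gamma$ be the free group on $S = \{g_1, g_2\}$, and put
$$M := \frac14 \sum_{g \in S} (g + g^{-1}) \in \CC[\Gamma].$$
For $t \in \RR$, let $\gamma \mapsto A_\gamma(t)$ be the representation
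given by
$$A_{g_1}(t) = \begin{pmatrix} 1 & t \\ 0 & 1 \end{pmatrix}, \qquad
  A_{g_2}(t) = \begin{pmatrix} 1 & 0 \\ t & 1 \end{pmatrix}.$$
It defines an action on the real projective line $\PP$. This action is
faithful for $t = 2$, by the ping-pong lemma. The entries of $A_\gamma(t)$
belong to $\ZZ[t]$, so it is also faithful for every transcendental $t$.

If $\Gamma'$ is a normal subgroup of $\Gamma$, we regard
$X = \Gamma/\Gamma'$ as a graph with edges $\{v, gv\}$, $g \in S$. Its
{\em girth} is the least length of a non-trivial element of $\Gamma'$. We
need two more facts.
\begin{enumerate}[(A)]
\setcounter{enumi}{4}
\item The map $K_*(C^*(\Gamma)) \to K_*(C^*_r(\Gamma))$ is an isomorphism
\cite{Cuntz}.
\item There are $\lambda \in (0,1)$ and finite quotients
$X_n = \Gamma/\Gamma_n$ of girth greater than $192n + 9$ such that
$M \le \lambda$ on the orthogonal complement of the constants in
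$\ell^2(X_n)$, and $\|M\| \le \lambda$ on $\ell^2(\Gamma)$.
\end{enumerate}
To obtain (F), reduce the matrices $A_\gamma(2)$ modulo sufficiently large
primes. The uniform gap follows from Selberg's theorem \cite{Lubotzky}, and
the norm of $M$ on $\ell^2(\Gamma)$ is $\sqrt3/2$ \cite{Kesten}. We fix
$\lambda$ and the $X_n$ once and for all.

Suppose that $\Gamma$ acts on a set and that $\gamma = l_k \cdots l_1$ is a
reduced word. The {\em path of $\gamma$ at $x$} is the sequence
$x, l_1x, l_2l_1x, \ldots, \gamma x$.

\subsection{Planar models}
Let $D$ be the closed unit disc of $\RR^2$.

\begin{definition}\label{def.model}
Let $X = \Gamma/\Gamma'$ be finite and $0 < \e \le 1$. A {\em planar model of
$X$ of slope $\e$} consists of
\begin{itemize}
\item diffeomorphisms $\phi_g$ of $D$, $g \in S$, each joined to the
identity by a smooth isotopy with compact support in the interior of $D$;
\item a smooth function $h : D \to [0,7]$, the {\em height}, equal near
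$\pa D$ to a constant $\ge 6$;
\item a set $B$, functions $H_v : B \to [0,\infty)$, and injections
$j_v : \{H_v < 7\} \to D$ with disjoint images, for $v \in X$.
\end{itemize}
They are required to satisfy the following conditions.
\begin{enumerate}[(a)]
\item $|H_{gv} - H_v| \le \e$ and $|h \circ \phi_g - h| \le \e$ for
$g \in S$.
\item $h(w) < 6$ if, and only if, $w = j_v(y)$ with $H_v(y) < 6$. In that
case $h(w) = H_v(y)$ and $\phi_g^{\pm1}(w) = j_{g^{\pm1}v}(y)$.
\item For every $y \in B$, the set $\{v \in X,\ H_v(y) > 0\}$ spans a forest
in $X$.
\item There is $y_0 \in B$ with $H_v(y_0) = 0$ for all $v$.
\end{enumerate}
\end{definition}

Thus the low part of $D$ is a union of sheets that $\Gamma$ permutes as it
permutes $X$. Nothing is assumed about the orbits in the high part. We shall
prove in Section \ref{sec.model} that $X_n$ has a planar model of slope
$1/n$. The purpose of the definition is the next lemma.

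\begin{lemma}\label{lemma.path}
Let $\gamma \neq 1$, and let $w_0, \ldots, w_k$ be a path of $\gamma$ in a
planar model. Assume that $|h(w_i) - h(w_l)| < 2$ for all $i, l$ and that
$h(w_i) < 3$ for some $i$. Then $w_k = w_0$ if, and only if,
$\gamma \in \Gamma'$. In that case $h$ vanishes at some point of the path,
and hence $h < 2$ on the whole path.
\end{lemma}

\begin{proof}
We have $h < 5$ on the path. By (b), there is a single $y \in B$ such that
$w_i = j_{v_i}(y)$, where $v_0, \ldots, v_k$ is a path of $\gamma$ in $X$.
The $j_v$ have disjoint images and $\Gamma'$ is normal, which gives the first
assertion. If $\gamma \in \Gamma'$, then $v_0, \ldots, v_k$ is a closed path
of positive length without backtracking. It cannot lie in a forest, so (c)
gives an index $i$ with $h(w_i) = H_{v_i}(y) = 0$.
\end{proof}

\section{The groupoid $G$}\label{sec.G}

We fix a planar model of slope $1/n$ for each $X_n$. In this section we
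assemble these models into one action and then cut it.

\subsection{An action on a four-manifold}
Write $S^2 = \RR^2 \cup \{\infty\}$, and let $o$ be the origin. Let $D_n$ be
the closed disc with center $(2^{-n}, 0)$ and radius $r_n < 2^{-n-3}$. We
transport the $n$th model to $D_n$ by a similarity, and we denote its height
by $h_n$. We choose $r_n$ so small that the first $n$ time derivatives of the
transported isotopies are bounded by $1/n$.

Extending by the identity outside the discs, we obtain homeomorphisms
$\phi_g$ of $S^2$ and isotopies $\phi_{g,\tau}$, $\tau \in [0,1]$, from the
identity to $\phi_g$. They are smooth away from $o$, and all their
$\tau$-derivatives are jointly continuous on $[0,1] \times S^2$.

Define $\psi_g : S^2 \to \RR$ by $\psi_g := h_n \circ \phi_g - h_n$ on $D_n$
and $\psi_g := 0$ elsewhere. It is smooth away from $o$. It is continuous at
$o$ because $|\psi_g| \le 1/n$ on $D_n$.

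Next, choose a continuous function $t_0 : S^2 \to [0,1]$ that is smooth away
from $o$, vanishes at $o$, and depends only on $|w|$. We take it equal to a
transcendental constant $t_n$ on the band
$\frac78 2^{-n} \le |w| \le \frac98 2^{-n}$, and strictly increasing in $|w|$
outside these bands. Let $\beta : \RR \to [0,1]$ be smooth, with $\beta = 0$
on $(-\infty, 2]$ and $\beta = 1$ on $[3, \infty)$. Put
$$t(w) := t_n\, \beta(h_n(w)) \ \text{ for } w \in D_n, \qquad
  t(w) := t_0(w) \ \text{ elsewhere}.$$
Then $t$ is continuous, smooth away from $o$, and $t(o) = 0$.

We let $\Gamma$ act on $Z := S^2 \times (\RR/10\ZZ) \times \PP$ by the
homeomorphisms
\begin{equation}\label{eq.T}
  T_g(w, s, \theta) :=
  \big(\phi_g(w),\ s + \psi_g(w),\ A_g(t(w))\,\theta\big), \qquad g \in S.
\end{equation}
We write $T_\gamma$ for the action of $\gamma \in \Gamma$. Every point with
$w = o$ is fixed.

\subsection{Cutting the action}
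Let $I := (-1,1) \subset \RR/10\ZZ$ and
$$\Omega := S^2 \times I \times \PP .$$
For $\gamma \in \Gamma$, let $\Omega_\gamma$ be the open set of those $x$
such that the {\em whole path} of $\gamma$ at $x$ lies in $\Omega$.

\begin{definition}\label{def.G}
We denote by $G$ the \'etale groupoid, with units $\Omega$, formed by the
germs $[\gamma, x]$ of $T_\gamma$ at $x$, for $\gamma \in \Gamma$ and
$x \in \Omega_\gamma$.
\end{definition}

This is the groupoid of germs of the pseudogroup generated by the maps
$T_g : \Omega_g \to \Omega$, since reducing a word only removes points from
its path. It is smaller than the restriction to $\Omega$ of the groupoid of
germs of the action, in the same way as the groupoid of an open subset is
smaller than the restricted groupoid in \cite{MN}.

Consider a path in $\Omega$ lying over $D_n$. Since $|\psi_g| \le 1$, the
real number $s - h_n(w)$ is constant along it. Therefore
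\begin{equation}\label{eq.osc}
  \text{$h_n$ varies by less than $2$ along any path in $\Omega$ over
  $D_n$.}
\end{equation}

\begin{lemma}\label{lemma.germ}
Let $\gamma \neq 1$ and $x = (w,s,\theta) \in \Omega_\gamma$. The germ
$[\gamma, x]$ is trivial if, and only if, there is $n$ such that
$w \in D_n$, $\gamma \in \Gamma_n$, and $h_n$ vanishes at some point of the
path of $\gamma$ at $w$.
\end{lemma}

\begin{proof}
Assume that the condition holds. Then $w$ is interior to $D_n$. For
$x' \in \Omega_\gamma$ close to $x$, the path of $\gamma$ at $x'$ lies over
$D_n$ and contains a point of height less than $3$. By \eqref{eq.osc} and
Lemma \ref{lemma.path}, its first coordinate returns to its initial value,
and $h_n < 2$ along it. Hence $s$ also returns to its initial value.
Moreover $t = 0$ along the path, so $\theta$ does not move. Thus
$T_\gamma x' = x'$.

For the converse, assume that $[\gamma, x]$ is trivial. Suppose first that
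$w$ lies in no disc; this includes the case $w = o$. Then there are points
$w'$ arbitrarily close to $w$ that lie in no disc and for which $t(w')$ is
transcendental. Over such a point, $T_\gamma$ acts on $\PP$ by
$A_\gamma(t(w'))$, which has at most two fixed points. This is a
contradiction.

So $w \in D_n$ for some $n$. If $h_n \ge 3$ along the whole path, then
$T_\gamma$ acts on the last coordinate over $w$ by $A_\gamma(t_n)$, which
gives the same contradiction. Hence $h_n < 3$ somewhere on the path. The path
is closed, so Lemma \ref{lemma.path} gives the condition.
\end{proof}

\begin{proposition}\label{prop.Hausdorff}
The groupoid $G$ is Hausdorff.
\end{proposition}

\begin{proof}
We must show that, for $\gamma \neq 1$, the set of points of $\Omega_\gamma$
where $T_\gamma$ has trivial germ is closed in $\Omega_\gamma$. For fixed
$n$, the condition of Lemma \ref{lemma.germ} is closed, because $D_n$ is
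compact and $h_n$ is continuous on $D_n$. Since the girths tend to infinity,
$\gamma$ belongs to $\Gamma_n$ for only finitely many $n$.
\end{proof}

\subsection{The fibers of $G$}
We regard $G_x$ as a graph, joining an arrow to its left product with the
germ of a generator. We say that an orbit of $G$ is {\em of type $n$} if it
contains a point $(w,s,\theta)$ with $w \in D_n$ and $h_n(w) = 0$. The other
orbits are said to be {\em of tree type}.

\begin{lemma}\label{lemma.fibers}
\begin{enumerate}[(a)]
\item If the orbit of $x$ is of tree type, then $\gamma \mapsto [\gamma,x]$
identifies the subtree $\{\gamma,\ x \in \Omega_\gamma\}$ of $\Gamma$ with
$G_x$. The isotropy group of $x$ is a subgroup of $\Gamma$.
\item Let $x = (j_{v_0}(y), s, \theta) \in \Omega$ lie over $D_n$, with
$H_{v_0}(y) = 0$. Put $s_v := s + H_v(y)$ for $v \in X_n$. Let $Y$ be the
connected component of $v_0$ in the subgraph of $X_n$ spanned by
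$\{v,\ |s_v| < 1\}$. Then the isotropy group of $x$ is trivial, and $G_x$
identifies with $Y$. The arrow corresponding to $v$ has range
$(j_v(y), s_v, \theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x \in \Omega_\gamma \cap \Omega_{\gamma'}$, then
$x \in \Omega_{\gamma'^{-1}\gamma}$ whenever $T_\gamma x = T_{\gamma'}x$.
Part (a) therefore follows from Lemma \ref{lemma.germ}.

In (b) we have $H_v(y) < 2$ for $v \in Y$. By conditions (a) and (b) of
Definition \ref{def.model}, the map $T_g^{\pm1}$ sends
$(j_v(y), s_v, \theta)$ to a point whose first two coordinates are
$j_{g^{\pm1}v}(y)$ and $s_{g^{\pm1}v}$. This point lies in $\Omega$ exactly
when $g^{\pm1}v \in Y$. In that case $t = 0$ at both ends of the edge, so
$\theta$ is unchanged. This describes the orbit. A word whose path at $x$
stays in $\Omega$ and is closed belongs to $\Gamma_n$, and so it has trivial
germ by Lemma \ref{lemma.germ}.
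\end{proof}

\section{Properties of the reduced $C^*$-algebra}\label{sec.prop}

We now show that $\Lambda_*$ is not surjective for $G$. We first define two
morphisms on $C^*_r(G)$, and then an invertible element that they tell apart.

\subsection{Two morphisms}
Fix $\theta_0 \in \PP$. The set $F := \{o\} \times I \times \{\theta_0\}$ is
closed in $\Omega$ and invariant. By Lemma \ref{lemma.fibers}(a), we have
$G_F = \Gamma \times I$. Restriction to $F$ therefore gives morphisms
$$\tilde\rho : C^*(G) \to C_0(I) \otimes C^*(\Gamma), \qquad
  \rho : C^*_r(G) \to C_0(I) \otimes C^*_r(\Gamma).$$
Let $1_\Gamma : C^*(\Gamma) \to \CC$ be the trivial representation.

\begin{lemma}\label{lemma.e}
There is a morphism $e : C^*_r(G) \to C_0(I)$ such that
$e \circ \Lambda = ({\rm id} \otimes 1_\Gamma) \circ \tilde\rho$.
\end{lemma}

\begin{proof}
For $\xi \in C_c(G)$, put
$e(\xi)(s) := \sum_\gamma \xi([\gamma, (o,s,\theta_0)])$. We have to bound
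this number by the reduced norm of $\xi$.

Take $y_0$ as in Definition \ref{def.model}(d) for the $n$th model, and put
$x_{n,v} := (j_v(y_0), s, \theta_0)$. By Lemma \ref{lemma.fibers}(b), these
points form one orbit, with $Y = X_n$. Let $\pi_n$ be the corresponding
regular representation on $\ell^2(X_n)$, and let $\eta_n$ be the positive
constant unit vector.

The space $C_c(G)$ is spanned by the functions $\xi$ that are supported in
one bisection $\{[\gamma,x],\ x \in \Omega_\gamma\}$ and are given there by a
function $\xi_0 \in C_c(\Omega_\gamma)$. For such a function,
$$\langle \pi_n(\xi)\eta_n, \eta_n \rangle
  = \frac1{|X_n|} \sum_{v \in X_n} \xi_0(x_{n,v})
  \longrightarrow \xi_0(o,s,\theta_0) = e(\xi)(s),$$
because the discs $D_n$ shrink to $o$. By linearity, the same limit formula
holds for all $\xi \in C_c(G)$. Hence $|e(\xi)(s)| \le \|\xi\|_r$.
\end{proof}

\begin{corollary}\label{cor.obstruction}
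Let $c \in K_1(C^*_r(G))$ be in the range of $\Lambda_*$. If $\rho_*c = 0$,
then $e_*c = 0$.
\end{corollary}

\begin{proof}
Write $c = \Lambda_*\tilde c$. The class $\tilde\rho_*\tilde c$ belongs to
$K_1(C_0(I) \otimes C^*(\Gamma)) \simeq K_0(C^*(\Gamma))$. Its image in
$K_0(C^*_r(\Gamma))$ is $\rho_*c = 0$, so it vanishes by (E). Lemma
\ref{lemma.e} then gives $e_*c = 0$.
\end{proof}

\subsection{An invertible element}
We choose three functions.
\begin{itemize}
\item $\zeta \in C_c(I)$ takes values in $[0,1]$ and equals $1$ on
$[-\frac34, \frac34]$.
\item $f := \exp(2\pi i \alpha) - 1$, where $\alpha : I \to [0,1]$ is smooth,
equals $0$ for $s \le -\frac12$, and equals $1$ for $s \ge \frac12$.
\item $k : \RR \to [0,1]$ is continuous, vanishes on $(-\infty, \lambda]$,
and satisfies $k(1) = 1$.
\end{itemize}
We regard $\zeta$ and $f$ as functions on $\Omega$. Let $L \in C_c(G)$ be the
sum, over the four letters $l \in S \cup S^{-1}$, of the functions
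$$[l, x] \longmapsto \tfrac14\, \zeta(T_l x)\, \zeta(x), \qquad
  x \in \Omega_l.$$
It is self-adjoint, and we put $P := k(L) \in C^*_r(G)$.

By Lemma \ref{lemma.fibers}, $\pi_x(L)$ is the operator $\zeta M \zeta$ on a
subgraph of $\Gamma$ or of some $X_n$. In the first case its norm is at most
$\lambda$. Therefore
\begin{equation}\label{eq.tree}
  \pi_x(P) = 0 \quad \text{if the orbit of $x$ is of tree type.}
\end{equation}

\begin{lemma}\label{lemma.invertible}
There is $n_0$ such that, for every $n \ge n_0$ and every $x$ whose orbit is
of type $n$, the operator $1 + \pi_x(fP)$ has an inverse of norm at most $2$.
\end{lemma}

\begin{proof}
We may take $x$ and $Y \subset X_n$ as in Lemma \ref{lemma.fibers}(b). Let
$f_Y$ and $\zeta_Y$ be the functions on $X_n$ equal to $f(s_v)$ and
$\zeta(s_v)$ on $Y$, and to zero elsewhere. Extended by zero to
$\ell^2(X_n)$, the operator $\pi_x(fP)$ is $f_Y\, k(\zeta_Y M \zeta_Y)$. By
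(F), the operator $E := k(M)$ is the orthogonal projection onto the
constants. We claim that, uniformly in $x$,
\begin{equation}\label{eq.limits}
  \| f_Y\, k(\zeta_Y M \zeta_Y) - f_Y E \| \to 0
  \quad \text{and} \quad \|[f_Y, E]\| \to 0
  \quad \text{as } n \to \infty.
\end{equation}

Let $\delta > 0$, and let $q$ be a polynomial of degree $d$ with
$|q - k| \le \delta$ on $[-1,1]$. The function $v \mapsto s_v$ changes by at
most $1/n$ along each edge of $X_n$. If $n \ge 4d$, every vertex within
distance $d$ of the support of $f_Y$ therefore lies in $Y$ and satisfies
$|s_v| \le \frac34$. Hence $f_Y\, q(\zeta_Y M \zeta_Y) = f_Y\, q(M)$, and the
first norm in \eqref{eq.limits} is at most $4\delta$.

For $n \ge 2$, the function $f_Y$ changes by at most $\|f'\|_\infty/n$ along
each edge. Indeed, if an edge joins $v \in Y$ to a vertex outside $Y$, then
$|s_v| \ge 1 - 1/n$, and so $f_Y(v) = 0$. It follows that
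$\|[f_Y, M]\| \le \|f'\|_\infty/n$, and thus $\|[f_Y, q(M)]\| \to 0$. Since
$\|q(M) - E\| \le \delta$ and $\delta$ is arbitrary, the claim follows.

The function $z := 1 + f_Y$ has modulus one. The operator
$U := 1 + f_YE = (1 - E) + zE$ satisfies
$$U^*U = 1 + (1-E)\,z\,E + E\,\bar z\,(1-E).$$
So $\|U^*U - 1\| \to 0$ by \eqref{eq.limits}. As $\ell^2(X_n)$ is finite
dimensional, the first limit in \eqref{eq.limits} completes the proof.
\end{proof}

\begin{theorem}\label{thm.G}
The map $\Lambda_* : K_1(C^*(G)) \to K_1(C^*_r(G))$ is not surjective.
\end{theorem}

\begin{proof}
Let $\chi$ be a continuous function on $S^2$ that equals $0$ on $D_n$ for
$n < n_0$, and equals $1$ at $o$ and on $D_n$ for $n \ge n_0$. Consider the
element
$$u := 1 + \chi f P$$
of the unitization of $C^*_r(G)$. By \eqref{eq.tree} and Lemma
\ref{lemma.invertible}, every $\pi_x(u)$ has an inverse of norm at most $2$.
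So $u$ is invertible and defines a class $[u] \in K_1(C^*_r(G))$.

We have $\rho(L) = \zeta^2 \otimes M$, which has norm at most $\lambda$.
Hence $\rho(u) = 1$. On the other hand, $e(L) = \zeta^2$, and
$k(\zeta^2) = 1$ on the support of $f$. Hence
$$e(u) = 1 + f = \exp(2\pi i\alpha),$$
which generates $K_1(C_0(I)) \simeq \ZZ$. By Corollary
\ref{cor.obstruction}, $[u]$ is not in the range of $\Lambda_*$.
\end{proof}

\section{Attaching cylindrical ends}\label{sec.ends}

In this section we realize $G$, up to equivalence, as an open part of the
holonomy groupoid of a closed foliated manifold.

\subsection{The plug}
Let $b \ge 0$ be a smooth function on $\RR/10\ZZ$ that is positive exactly on
$I$. Let $m \ge 0$ be a smooth even function on $[-2,2]$ that vanishes
exactly at $\pm1$. Let $\nu$ be a smooth odd function with compact support in
$(-2,2)$ such that $\nu(1) \neq 0$. Denote by $\pa_\theta$ the rotation field
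of $\PP$. Following \cite{Wilson}, we consider the vector field
$$W := \big(m(r) + b(s)\big)\,\pa_r + \nu(r)\,\pa_\theta$$
on $[-2,2] \times Z$. It has no zeros, it preserves $w$ and $s$, and it is a
positive multiple of $\pa_r$ near $r = \pm2$.

\begin{lemma}\label{lemma.plug}
\begin{enumerate}[(a)]
\item If $x \in \Omega$, the orbit through $(-2,x)$ reaches $(2,x)$.
\item If $x \notin \Omega$, the orbits through $(-2,x)$ and $(2,x)$ do not
cross the plug.
\item The closed orbits are the circles $\{r = \pm1\}$ with $w$ and
$s \notin I$ fixed. On every other orbit, $r$ is strictly increasing.
\item The fixed point set of a non-zero power of the local return map of a
closed orbit has empty interior.
\end{enumerate}
\end{lemma}

\begin{proof}
If $s \in I$, the orbit crosses the plug and $\theta$ changes by
$$\int_{-2}^2 \frac{\nu(r)}{m(r) + b(s)}\,dr = 0,$$
the integrand being odd. If $s \notin I$, the hypersurfaces $r = \pm1$ are
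tangent to $W$ and cannot be crossed. This proves (a), (b), and (c). By (c),
a fixed point of a non-zero power of the return map satisfies $r = \pm1$,
which gives (d).
\end{proof}

\subsection{The foliation}
For $g \in S$ and $\tau \in [0,1]$, put
$$T_{g,\tau}(w,s,\theta) :=
  \big(\phi_{g,\tau}(w),\ s + \tau\psi_g(w),\ A_g(\tau t(w))\,\theta\big).$$
This is an isotopy of homeomorphisms from the identity to $T_g$. It is smooth
away from $w = o$, and all its $\tau$-derivatives are jointly continuous.

We define a one-dimensional foliation $\mathcal L_g$ of $[-2,7] \times Z$ in
three parts.
\begin{itemize}
\item Over $[-2,2]$, the leaves are the orbits of $W$.
\item Over $[2,3]$, they are the curves
$r \mapsto (r, T_{g,\tau(r)}(x))$. Here $\tau(r)$ is smooth, equal to $0$
near $2$, and equal to $1$ near $3$.
\item Over $[3,7]$, we put a second copy of the plug.
\end{itemize}
By Lemma \ref{lemma.plug}, the leaf through $(-2,x)$ reaches $r = 7$ if, and
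only if, both $x$ and $T_gx$ belong to $\Omega$. This means that
$x \in \Omega_g$, and the leaf then arrives at $(7, T_gx)$.

Write $\Sigma$ as the union of a sphere with four holes $\Sigma_0$ and two
annuli $S^1 \times [-2,7]$, one for each $g \in S$.

\begin{definition}\label{def.F}
Let $V := \Sigma \times Z$. We denote by $\maF$ the foliation of $V$ that is
given by the sets $\Sigma_0 \times \{x\}$ over $\Sigma_0$, and by
$S^1 \times \mathcal L_g$ over the annulus of $g$.
\end{definition}

All the pieces are horizontal near the junctions. So $\maF$ is of class
$C^{\infty,0}$, and it is $C^\infty$ outside the submanifold $\{w = o\}$,
which has codimension two.

We identify $Z$ with the fiber of $V$ over an interior point of $\Sigma_0$.
Let $V_0$ be the union of the leaves that meet $\Omega$; it is an open
saturated set. Let $V_1 := V \smallsetminus V_0$, and let $\maG$ be the
holonomy groupoid of $\maF$.

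\begin{proposition}\label{prop.foliation}
\begin{enumerate}[(a)]
\item $\maG$ is Hausdorff, and its isotropy groups are free.
\item $\maG_{V_0}$ is equivalent to $G$.
\item The map $\Lambda : C^*(\maG_{V_1}) \to C^*_r(\maG_{V_1})$ is an
isomorphism.
\end{enumerate}
\end{proposition}

\begin{proof}
Loops contained in a set $\Sigma_0 \times \{x\}$ have trivial holonomy, and
so do the circles $S^1 \times \{pt\}$ in the annuli. By Lemma
\ref{lemma.plug}, there are four kinds of leaves.
\begin{enumerate}[(1)]
\item A leaf in $V_0$ is a union of sets $\Sigma_0 \times \{x\}$, where $x$
runs through an orbit of $G$. An annulus joins $\Sigma_0 \times \{x\}$ to
$\Sigma_0 \times \{T_gx\}$ whenever $x \in \Omega_g$, and the holonomy across
it is the germ of $T_g$. Each remaining boundary circle carries a
half-infinite cylinder.
\item The leaf through a point $x \in Z \smallsetminus \Omega$ is
$\Sigma_0 \times \{x\}$ with four half-infinite cylinders attached.
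\item Some leaves are cylinders $S^1 \times \ell$, where $\ell$ is a
non-compact leaf of $\mathcal L_g$ that does not reach $r = -2$ or $r = 7$.
\item The remaining leaves are tori $S^1 \times \ell$, where $\ell$ is a
closed orbit of a plug.
\end{enumerate}

By (1), the restriction of $\maG$ to the transversal $\Omega$ is $G$. This
transversal meets every leaf of $V_0$, which proves (b).

We next apply the criterion for the Hausdorff property. For a loop in a leaf
of the first kind, it holds by Proposition \ref{prop.Hausdorff}. Leaves of
the second and third kinds have no holonomy. For a torus, every holonomy germ
is a power of the return map, and the criterion holds by Lemma
\ref{lemma.plug}(d). The holonomy group of a torus is thus $\ZZ$. The
holonomy groups of leaves of the first kind are free by Lemma
\ref{lemma.fibers}. This proves (a).

The leaves in $V_1$ are those of the last three kinds. A leaf of the second
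kind meets the transversal $Z$ exactly once. A leaf of the third kind meets a
transversal $\{pt\} \times \{r\} \times Z$ exactly once, for a suitable $r$,
because $r$ is strictly increasing on $\ell$. A leaf of the fourth kind is
compact. So all the leaves in $V_1$ are locally closed, and the orbit space
of $\maG_{V_1}$ is $T_0$. Its isotropy groups are trivial or infinite cyclic.
Hence (c) follows from (D).
\end{proof}

\section{A Higson--Lafforgue--Skandalis type theorem}\label{sec.thm}

It remains to see that the leaves in $V_1$ cannot repair the failure of
surjectivity. As with the faces in \cite{MN}, this comes from a comparison of
exact sequences.

\begin{lemma}\label{lemma.five}
If $\Lambda_* : K_1(C^*(\maG)) \to K_1(C^*_r(\maG))$ is surjective, then so
is $\Lambda_* : K_1(C^*(\maG_{V_0})) \to K_1(C^*_r(\maG_{V_0}))$.
\end{lemma}

\begin{proof}
Put $Q := C^*(\maG_{V_1})$. By (B), there are surjections
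$$Q \to C^*_r(\maG)/C^*_r(\maG_{V_0}) \to C^*_r(\maG_{V_1}).$$
Their composition is an isomorphism by Proposition \ref{prop.foliation}(c),
so each of them is an isomorphism. We obtain a commutative diagram with exact
rows
\begin{equation*}
\begin{CD}
K_0(Q) @>{\pa}>> K_1(C^*(\maG_{V_0})) @>{i_*}>> K_1(C^*(\maG)) @>>> K_1(Q)\\
@| @VV{\Lambda_*}V @VV{\Lambda_*}V @|\\
K_0(Q) @>{\pa_r}>> K_1(C^*_r(\maG_{V_0})) @>{i_*}>> K_1(C^*_r(\maG))
@>>> K_1(Q).
\end{CD}
\end{equation*}
Let $c \in K_1(C^*_r(\maG_{V_0}))$, and write $i_*c = \Lambda_*c_1$. The
image of $c_1$ in $K_1(Q)$ vanishes, so $c_1 = i_*c_2$ for some $c_2$. Then
$c - \Lambda_*c_2 = \pa_r c_3$ for some $c_3 \in K_0(Q)$. Hence
$c = \Lambda_*(c_2 + \pa c_3)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
We take the foliation of Definition \ref{def.F}. Property (i) was noted after
that definition, and (ii) is Proposition \ref{prop.foliation}(a). By Theorem
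\ref{thm.G}, Proposition \ref{prop.foliation}(b), and (C), the map
$\Lambda_*$ is not surjective on $K_1$ for $\maG_{V_0}$. Lemma
\ref{lemma.five} then gives (iii). The assertion about the assembly map
follows from (A).
\end{proof}

\begin{corollary}\label{cor.dimensions}
For all $p \ge 2$ and $q \ge 4$, there is a $C^{\infty,0}$ foliation of
dimension $p$ and codimension $q$ on a closed manifold, with Hausdorff
holonomy groupoid, whose assembly map is not surjective. If $q \ge 5$, it can
be chosen so that surjectivity fails for both $K_0$ and $K_1$.
\end{corollary}

\begin{proof}
Take the product of $(V,\maF)$ with the torus $T^{p-2}$, regarded as a single
leaf, and with the torus $T^{q-4}$, foliated by points. The first factor does
not change the equivalence class of the holonomy groupoid. The second one
tensors both $C^*$-algebras with $C(T^{q-4})$. For $q \ge 5$, each
$K$-group then contains $K_1$ of the original algebra as a natural direct
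summand.
\end{proof}

\begin{remark}
The construction gives no control on the transverse derivatives of the maps
$T_g$ as $w \to o$. It also says nothing about the injectivity of the
assembly map.
\end{remark}

\section{Construction of the planar models}\label{sec.model}

We finally prove the existence statement used in Section \ref{sec.G}. The
idea is to draw the graph on a sphere and to give each vertex its own copy of
that sphere. On the copy belonging to $v$, the height is large only along the
part of the drawing that is near $v$ in the graph.

\begin{proposition}\label{prop.model}
Let $n \ge 1$, and let $X = \Gamma/\Gamma'$ be a finite quotient of girth
greater than $192n + 9$. Then $X$ has a planar model of slope $1/n$.
\end{proposition}

\begin{proof}
The graph $X$ is simple and $4$-regular. We denote its path metric by $d$.
For an edge $a$, we write $d(v,a)$ for the distance from $v$ to the nearer
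endpoint of $a$.

\smallskip
{\em The drawing.}
Let $B := \RR^2 \cup \{\infty\}$. Choose points $p_v \in \RR^2$, $v \in X$,
and draw each edge as a straight segment. We take the points in general
position: no three of them are collinear, and no three segments pass through
a point other than a vertex.

For each edge $a$, choose smooth closed discs $N'_a$ and $N_a$ in $\RR^2$
such that the segment lies in the interior of $N'_a$, and $N'_a$ lies in the
interior of $N_a$. We take them so close to the segments that a family of
discs $N_a$ has a common point only if the corresponding segments do. Then,
for every $y \in B$,
\begin{equation}\label{eq.active}
  \text{the edges $a$ with $y \in N_a$ share a vertex, or there are at most
  two of them.}
\end{equation}
In particular, there are at most four such edges.

\smallskip
{\em The functions $H_v$.}
Let $\chi_a : B \to [0,1]$ be smooth, supported in $N_a$, and equal to $1$ on
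$N'_a$. Put
$$H_v(y) := \sum_a \chi_a(y)\, \max\Big(0,\ 8 - \frac{d(v,a)}{4n}\Big).$$
These functions are smooth, and they vanish at $y_0 := \infty$. This gives
condition (d) of Definition \ref{def.model}. At a given $y$, at most four of
the $\chi_a$ are non-zero, so $|H_{gv} - H_v| \le 1/n$. Moreover,
\begin{equation}\label{eq.high}
  H_v \ge 8 \ \text{ on } N'_a, \ \text{ for every edge $a$ containing $v$.}
\end{equation}

By \eqref{eq.active}, the set $\{v,\ H_v(y) > 0\}$ is contained in the union
of two balls of radius $R := 32n + 1$ in $X$. If their centers are more than
$2R + 1$ apart, the balls are disjoint and no edge joins them. Otherwise both
lie in one ball of radius $3R + 1$. The girth exceeds $6R + 3$, so every ball
of radius $3R + 1$ spans a tree. In both cases we obtain condition (c).

\smallskip
{\em The sheets.}
Each $B \smallsetminus \{p_v\}$ is diffeomorphic to $\RR^2$. Choose
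orientation preserving smooth embeddings
$$j_v : B \smallsetminus \{p_v\} \to \operatorname{int} D$$
with disjoint images. By \eqref{eq.high}, the domain of $j_v$ contains
$\{H_v < 8\}$.

Fix $g \in S$. For $v \in X$, let $a$ be the edge $\{v, gv\}$ and put
$E_{v,g} := B \smallsetminus \operatorname{int} N'_a$. This is a smooth
closed disc that contains neither $p_v$ nor $p_{gv}$. The maps
$\bigsqcup_v j_v$ and $\bigsqcup_v j_{gv}$ are therefore two orientation
preserving embeddings of the disjoint union $\bigsqcup_v E_{v,g}$ into
$\operatorname{int} D$. By the disc theorem \cite{Hirsch, Palais}, two such
embeddings of a finite union of closed discs into a connected surface differ
by a smooth ambient isotopy with compact support. We thus obtain $\phi_g$
with $\phi_g \circ j_v = j_{gv}$ on $E_{v,g}$, for every $v$. Applying
\eqref{eq.high} to the edges $\{v, gv\}$ and $\{g^{-1}v, v\}$, we get
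\begin{equation}\label{eq.equiv}
  \phi_g^{\pm1}(j_v(y)) = j_{g^{\pm1}v}(y) \quad \text{whenever }
  H_v(y) < 8 .
\end{equation}

\smallskip
{\em The height.}
Let $\sigma : \RR \to \RR$ be smooth, with $0 \le \sigma' \le 1$, such that
$\sigma(r) = r$ for $r \le 6$ and $\sigma$ is constant on $[7,\infty)$. Call
this constant $\sigma_\infty$; it lies in $[6,7]$. Define
$$h(j_v(y)) := \sigma(H_v(y)),$$
and put $h := \sigma_\infty$ outside the images of the $j_v$. The set
$\{H_v \le 7\}$ is a compact subset of $B \smallsetminus \{p_v\}$. Hence $h$
is smooth, and it is constant near $\pa D$. Condition (b) follows from
\eqref{eq.equiv}.

It remains to check that $|h(\phi_g w) - h(w)| \le 1/n$. If
$h(w) < \sigma_\infty$, then $w = j_v(y)$ with $H_v(y) < 7$. By
\eqref{eq.equiv}, the difference equals
$|\sigma(H_{gv}(y)) - \sigma(H_v(y))| \le 1/n$. If
$h(\phi_g w) < \sigma_\infty$, the same argument applies to $\phi_g^{-1}$. In
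the remaining case both values equal $\sigma_\infty$. This gives condition
(a) and finishes the proof.
\end{proof}

\end{document}
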